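\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{review}[theorem]{Review}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\Cc}{C_c^{\bullet}}
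\newcommand{\bs}{\backslash}
\newcommand{\nrm}{\operatorname{N}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\aug}{\operatorname{aug}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\WK}{\mathit{WK}}

\begin{document}

\title[Lichtenbaum's conjecture at $s=-1$]
{Tame kernel of a number field \\ and Lichtenbaum's conjecture at $s=-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-part of Lichtenbaum's formula for the leading
coefficient at $s=-1$ of the zeta function of an arbitrary number field.
The odd prime $p$ is subject to a condition which is automatic unless its
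ramification index in the Galois closure is divisible by $4$.
In particular the conjecture holds, up to the usual power of $2$, for all
number fields of degree at most $7$ and all number fields of square-free
discriminant.
\end{abstract}

\maketitle

\section{Introduction}

Lichtenbaum \cite{lich} extended the Birch-Tate conjecture to an arbitrary
number field $F$ as follows. Let $\zeta_F^*(-1)$ be the first non-zero
Taylor coefficient of $\zeta_F(s)$ at $s=-1$, let $\Reg(F)$ be the covolume
of $K_3(O_F)$ under the Beilinson regulator (normalized as in \cite{bjg}),
and put $w_j(F)=|H^0(F,\Q/\Z(j))|$.

\begin{conjecture}\label{conj}
Up to a power of $2$, one has
\[ |\zeta_F^*(-1)| = \frac{|K_2(O_F)|}{w_2(F)}\Reg(F). \]
\end{conjecture}

Borel \cite{borel} showed that the left side divided by the right side is
rational. We write $\delta(F)$ for the valuation of this quotient at a fixed
odd prime $p$. The conjecture is known for totally real fields by Wiles
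\cite{wiles}, and for abelian fields \cite{knf,hk}
(see \cite[Corollary 2.6]{bjg}). Elliptic units give partial results for
abelian extensions of imaginary quadratic fields (see \cite{sun}).
For totally real fields, Chen \cite{chen} has recently settled the power of
$2$, and also Yamazaki's version for tori \cite{yama}.
For other fields we know only of numerical evidence in the literature.

\begin{definition}
An odd prime $p$ is \emph{admissible} for $F$ if, in the Galois group of the
Galois closure of $F(\mu_p)$ over $\Q$, a decomposition group at $p$ contains
an element of order two which acts non-trivially on $\mu_p$.
\end{definition}

This holds whenever the ramification index of $p$ in the Galois closure of
$F$ is not divisible by $4$ (Lemma \ref{adm}). We shall prove the following.

\begin{theorem}\label{main}
Let $F$ be any number field. If $p$ is admissible for $F$, then the $p$-part
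of Conjecture \ref{conj} holds, that is, $\delta(F)=0$.
\end{theorem}

\begin{corollary}\label{cor}
Conjecture \ref{conj} is true if $[F:\Q]\le 7$, if the discriminant of $F$ is
square-free, or if no ramification index of an odd prime in the Galois
closure of $F$ is divisible by $4$.
\end{corollary}

Corollary \ref{tori} gives the corresponding formula for tori which need not
be split by a totally real field.

\begin{remark}
We do not treat $p=2$, nor the odd primes which are not admissible.
The latter are finite in number for each $F$.
\end{remark}

For totally imaginary $F$, the number $\zeta_F^*(-1)/\Reg(F)$ is essentially
the index, in an exterior power of $K_3(F)$, of the fundamental class of
$\SL_2(O_F)$. We show that this class is the first member of a system which
behaves like a Kolyvagin system. To see that the system is non-zero modulo
$p$, we work with $\GL_m$, where $m=[F(\mu_p):F]$. Smith theory shows that
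the analogous system for $\GL_m$ is non-zero, and passing to the boundary
face with Levi subgroup $\GL_2\times\GL_{m-2}$ isolates the weight two.
The roots of unity at the places above $p$ are accounted for by spaces of
$p$-adic hermitian forms. This is where the involution is needed.

Several ideas are borrowed. The use of fundamental classes goes back to
Borel \cite{borel}; see also \cite{bjg}, and \cite{cv} for $K_2$ and the
homology of arithmetic $3$-manifolds. Brown \cite{brown} related zeta values
of totally real fields to class numbers through torsion in arithmetic
groups; see \cite{tv} for Smith theory in this setting. The formalism at the
auxiliary primes is modelled on \cite{mr}, \cite{spiess} and \cite{venk}.
The classes of \S\ref{sect:padic} are a form of those of Sullivan
\cite{sullivan} (cf. \cite{clausen}), and the alternating sums of
\S\ref{sect:wild} imitate Kottwitz's Euler-Poincar\'e functions \cite{kott}.
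The final local-global argument is in the spirit of Deligne \cite{deligne}.

In \S2 we set up a notion of integration, and \S3 contains the local
computations. Theorem \ref{main} is proved in \S4.

\subsection{Conventions}
We put $R=\Z/p^k$, and write $\ord$ for a normalized valuation.
For a ring $A$ containing $1/p$, we write $H_1(A)$ for the Pontryagin dual of
the \'etale cohomology group $H^1(A,R(2))$. For a local field of residue
characteristic $\ell\ne p$, Haar measures are normalized so that open
pro-$\ell$ subgroups have volume a power of $\ell$. Parabolic induction is
not normalized. A quantity depending on $k$ is \emph{bounded} if it is so as
$k\to\infty$.

\section{Measures attached to a group action}

\subsection{Definition and basic properties}
Our spaces are locally compact, and are locally the product of a finite
polyhedron and a profinite set. If a group $\Gamma$ acts on $X$, the complex
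$\Cc(X)$ of compactly supported cochains with coefficients in $R$ is an
object of the derived category of $R[\Gamma]$-modules. When $X$ is totally
disconnected, it is the module $C_c(X)$ of locally constant functions with
compact support.

\begin{definition}
A \emph{measure of degree $n$} on the $\Gamma$-space $X$ is a morphism
$\mu:\Cc(X)\to R[n]$ in this derived category. If $\Gamma$ is locally
profinite and $\mu$ is a morphism in the derived category of smooth modules,
we call $\mu$ \emph{smooth}.
\end{definition}

An invariant orientation of an $n$-manifold is a measure of degree $-n$.
Counting measures and $\ell$-adic Haar measures have degree $0$.
One can form products of measures, multiply them by equivariant cohomology
classes of $X$, push them forward along proper maps, and pull them back along
local homeomorphisms (by summing over fibres). For a finite covering $\pi$
and an invariant locally constant function $f$, we have
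$\pi_*(f\cdot\pi^*\mu)=(\pi_*f)\mu$.

If a discrete normal subgroup $\Gamma'$ acts freely and properly, then
$\Cc(\Gamma'\bs X)$ is the complex $\Cc(X)_{h\Gamma'}$ of homotopy
coinvariants, so $\mu$ descends to $\Gamma'\bs X$. If this quotient is
compact and $n=0$, we call $\mu(1)\in R$ its \emph{mass}.

\subsection{$p$-adic vector spaces}\label{sect:padic}
Let $V$ be a $\Q_p$-vector space of dimension $n$, and let $\Lambda$ be a
lattice. For an affine automorphism $g$ put
$\ori(g)=\det(g)|\det(g)|_p\in\Z_p^*$, and call $g$ \emph{special} if
$\ori(g)\equiv1 \bmod p$. For the discrete group $V$ of translations we have
\[ H_i(V,C_c(V))=\varinjlim_j H_i(p^j\Lambda,R), \]
where the transition maps are transfers. They act on
$H_i(p^j\Lambda,R)\cong\bigwedge^i\Lambda\otimes R$ as $p^{n-i}$, so the limit
vanishes unless $i=n$. Passing to homotopy coinvariants thus gives a morphism
\[ \mu_V : C_c(V)\to R(\ori)[n], \]
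equivariant for the affine group. For $R=\F_p$ it is a measure for any group
of special maps.

\begin{lemma}\label{linear}
\begin{enumerate}
\item Let $R=\F_p$ and $V=V_1\oplus V_2$. Then
$\mu_V=\pm\mu_{V_1}\otimes\mu_{V_2}$. Let $Y\subset V_1$ be open. Consider two
actions of $\Gamma$ on $Y\times V_2$ by special affine maps of $V$ which cover
special affine maps of $V_1$. If they are conjugate by a map
$(y,x)\mapsto(y,A(y)x+b(y))$ with $A,b$ continuous and $A(y)$ special, then
this map preserves $\mu_V$.
\item For a compact subgroup $J\subset\GL(V)$, the morphism $\mu_V$ comes from
smooth $J$-equivariant morphisms which are compatible as $k$ varies.
\item If a group $\Pi$ of order $p$ acts linearly on $V$, preserving $\Lambda$
and with $V^\Pi=0$, then $\mu_V(1_\Lambda)\ne0$ in $H^n(\Pi,\F_p)$.
\item Let $V$ be a field not containing $\mu_p$, whose unit group $O^*$ acts by
special maps. Then $\mu_V(1_{O^*})$ generates $H^n(O^*,\F_p)$.
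\end{enumerate}
\end{lemma}

\begin{proof}
(1) The discrete group of continuous maps $Y\to V_2$ acts on $Y\times V_2$ by
translations. Its homology with coefficients in $C_c(Y\times V_2)$ is $C_c(Y)$,
placed in degree $\dim V_2$. Indeed this can be checked on the stalk at
$y\in Y$, where the maps vanishing at $y$ form a $\Q$-vector space acting
trivially. We obtain an integration along the fibres. It is equivariant for
all the maps in the statement, since they normalize the group.
Its composite with $\mu_{V_1}$ is $\pm\mu_V$. To see this we may take $Y=V_1$;
then both are $V\rtimes\Gamma$-equivariant, and such a morphism of degree $n$
is determined by its restriction to $V$.

(2) We may assume $J\Lambda=\Lambda$. In the smooth category,
\[ \Ext^i_{V\rtimes J}(C_c(V),R(\ori))
=\varprojlim_j H^i(p^j\Lambda\rtimes J,R(\ori))=H^{i-n}(J,R) \]
by the Hochschild-Serre spectral sequence, the limit being taken along
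corestrictions. The element $1\in H^0(J,R)$ is the morphism we want.
We denote its components by $\Theta_j$. If $J$ fixes $x$ modulo $p^j\Lambda$,
then $\mu_V(1_{x+p^j\Lambda})$ is the pull-back of $\Theta_j$ by
$g\mapsto(gx-x,g)$.

(3) Write $\Lambda=\Lambda_0\otimes\Z_p$ with $\Lambda_0$ free over
$\Z[\mu_p]$. Then $H^*(p^j\Lambda\rtimes\Pi,\F_p)$ is the equivariant
cohomology of the real torus $\Lambda_0\otimes\R/p^j\Lambda_0$. The classes of
the origin are compatible under corestriction, so they are $\pm\Theta_j$.
Hence $\mu_V(1_\Lambda)$ is the Euler class of $\Lambda_0\otimes\R$, which is
non-zero.

(4) Put $J_j=1+p^jO$. By continuity, for large $j$ the restriction of
$\Theta_0$ to $O\rtimes J_j$ is the pull-back of the top exterior class of
$O/p$. Multiplication by $p^j$ carries $\Theta_0$ to $\Theta_j$. So
$\mu_V(1_{J_j})$ is the pull-back of that class by $g\mapsto(g-1)/p^j$, and it
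generates $H^n(J_j,\F_p)$. Its corestriction is $\mu_V(1_{O^*})$, and
corestriction is bijective in the top degree.
\end{proof}

\subsection{Fixed points}\label{sect:fixed}
Let $R=\F_p$, let $\Pi$ be a group of order $p$, and let $(-)^{t\Pi}$ be the
complex computing Tate cohomology. Let $\mu$ be a measure of degree $n$ on a
$\Gamma\times\Pi$-space $X$. Restriction to $X^\Pi$ induces an isomorphism on
$\Cc(-)^{t\Pi}$, because $\Pi$ acts freely elsewhere. We get a morphism
\[ \Cc(X^\Pi)\to\Cc(X^\Pi)^{t\Pi}\cong\Cc(X)^{t\Pi}
\overset{\mu}{\to}\F_p^{t\Pi}[n]\cong\prod_{i\in\Z}\F_p[i], \]
that is, measures $\mu^{(i)}$ of degree $i$ on the $\Gamma$-space $X^\Pi$.
We say that $\mu$ \emph{begins with} $\nu$ if $\mu^{(i)}=0$ for $i<\deg\nu$,
if $\mu^{(\deg\nu)}$ is a non-zero multiple of $\nu$, and if $n-\deg\nu$ is
even. This notion is compatible with products, since non-zero elements of even
degree in $\hat H^*(\Pi,\F_p)$ are units. We need three examples.
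\begin{itemize}
\item If $X$ and $X^\Pi$ are Euclidean spaces, the orientation of $X$ begins
with that of $X^\Pi$, because both are isomorphisms.
\item The measure $\mu_V$ begins with $\mu_{V^\Pi}$, by Lemma \ref{linear}
(1) and (3).
\item A measure $\mu$ of degree $0$ on a totally disconnected space begins with
the measure $B^\Pi\mapsto\mu(B)$, where $B$ runs over the $\Pi$-stable compact
open sets.
\end{itemize}

\subsection{Chern classes}
\begin{review}\label{chern}
Let $\Gamma$ act with determinant one on a projective $A$-module.
The equivariant \'etale Chern class $c_2$ gives, by slant product, a map
\[ y : H_1(A)\to H^3(\Gamma,R), \]
functorial in $A$ and $\Gamma$. There is a similar map with $\Z_p$-coefficients,
defined on $H_1(A,\Z_p)=\varprojlim_k H_1(A)$.
\begin{enumerate}
\item If $A$ is a local field and $\Gamma=\SL_n(A)$, these classes come from
continuous cohomology. For this, one uses the rings of continuous $A$-valued
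functions on compact open subsets of the powers of $\Gamma$. By the theorem of
Fujiwara and Gabber \cite[\S6]{bm}, they have the same \'etale cohomology as
the rings of locally constant functions.
\item For a ring $A$ of $S$-integers containing $1/p$, Chern classes identify
$K_2(A)\otimes\Z_p$ and $K_3(A)\otimes\Z_p$ with $H^2(A,\Z_p(2))$ and
$H^1(A,\Z_p(2))$ \cite{tate,levine,ms}. The torsion subgroup of the latter is
$H^0(A,\Q_p/\Z_p(2))$.
\item Let $K/\Q_p$ be finite, with ring of integers $O$. Then $y$ identifies
$H^*(\SL_2(O),\Q_p)$ with the exterior algebra on $H_1(K,\Z_p)\otimes\Q_p$.
Indeed, by Lazard \cite{lazard} this ring is the exterior algebra on $H^3$, and
$H^3(\SL_n(O),\Q_p)$ is independent of $n\ge2$ and has dimension $[K:\Q_p]$.
Moreover $y$ is injective for large $n$, since the image of $K_3(O)$ spans
$H^1(K,\Q_p(2))$, by \cite{levine,ms} and the finiteness of the torsion in
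$K_2(K)$.
\end{enumerate}
\end{review}

\section{Local field}

\subsection{Places above $p$}\label{sect:wild}
Let $K/\Q_p$ be a finite extension containing $\mu_p$, with an involution
$\tau$ which inverts $\mu_p$. We assume that $K$ is unramified over the fixed
field $K^+$. Put $d=[K^+:\Q_p]$. Let $O,O^+$ be the rings of integers, $\varpi$ a
uniformizer of $K^+$, and $K^1$ the kernel of the norm $\nrm:K^*\to K^{+*}$.
Since $\mu_p\subset K$, every $K$-linear automorphism is special, and so is
multiplication on $K^+$ by an element of $\nrm K^*$. In particular $\GL_N(K)$
acts by special maps on the space $\Herm_N$ of hermitian forms on $K^N$.

Let $\cH\subset\Herm_N$ be the set of forms with determinant in $\nrm K^*$, and
$\cL_N$ the set of lattices in $K^N$. For $h\in\cH$, the chains of lattices
$\Lambda$ with $\varpi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$ are the
simplices of the building of the unitary group of $h$ \cite{bt}.
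Let $Y_K$ be the space of pairs $(h,\sigma)$, where $h\in\cH$ and $\sigma$ is
such a chain. The action of $\GL_N(K)$ on it is proper and cocompact.
For $R=\F_p$ we give $Y_K$ the pull-back of $\mu_{\Herm_N}$, multiplied by
$(-1)^{\dim\sigma}$. This measure has degree $dN^2$.

\begin{lemma}\label{wildfixed}
Let $T$ be the diagonal torus, and let $\zeta\in T$ have order $p$ and distinct
eigenvalues. The measure on $Y_K$ begins with a measure on $Y_K^\zeta$ whose
push-forward to $\cH^\zeta$ is a union of $2^{N-1}$ copies of the measured
$T$-space $(\nrm K^*)^N\subset(K^+)^N$.
\end{lemma}

\begin{proof}
The forms fixed by $\zeta$ are the diagonal ones. For such a form, the centralizer
of $\zeta$ in the unitary group is compact. So the simplices fixed by $\zeta$ form
a finite contractible complex, which has Euler characteristic $1$. The
push-forward is therefore the restriction of $\mu_{(K^+)^N}$.
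The $2^{N-1}$ orbits of $T$ on $\cH^\zeta$ are permuted transitively by the
$(c_i)\in(K^{+*})^N$ with $\prod c_i\in\nrm K^*$. These maps are special and
commute with $T$.
\end{proof}

\begin{lemma}\label{wildpar}
Let $K^N=V_0\oplus V_1$, and let $P=MU$ be the stabilizer of $V_0$, with
$M=\GL(V_0)\times\GL(V_1)$. There is a proper $P$-equivariant map
$Y_K\to\cH\times\cL_N$ such that the support of the push-forward measure is
$U\times Y'$, with a product measure. Here $P$ acts on $U$ by affine maps and
on $Y'$ through $M$, and $U$ carries $\mu_U$. The space $Y'$ is a finite union
of $M$-orbits of triples $(h_0,h_1,\Lambda)$, with $h_i$ a non-degenerate form on
$V_i$. On each orbit the measure is a multiple of the pull-back of
$\mu_{\Herm(V_0)}\otimes\mu_{\Herm(V_1)}$.
\end{lemma}

\begin{proof}
Fix $h$. Define the height of a vertex $\Lambda$ as the sum of the lengths of
$V_0\cap\Lambda$ and $V_0\cap\Lambda^\vee$, relative to a fixed lattice in $V_0$.
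Order the vertices of each simplex by height, breaking ties by inclusion, and send
$(h,\sigma)$ to $(h,\Lambda)$ with $\Lambda$ the first vertex of $\sigma$.
The push-forward measure has density $f(h,\Lambda)=1-\chi(\mathrm{Lk}^+)$,
where $\mathrm{Lk}^+$ is the part of the link of $\Lambda$ spanned by later
vertices. We claim that $f(h,\Lambda)=0$ if $h|_{V_0}$ is degenerate.

The link is the join of the posets of non-zero isotropic subspaces $I$ in the
hermitian spaces $A_1=\Lambda^\vee/\Lambda$ and
$A_2=\varpi^{-1}\Lambda/\Lambda^\vee$. Such an $I$ enlarges $\Lambda$,
respectively $\Lambda^\vee$. If $W\subset A_i$ is the subspace induced by $V_0$,
it changes the height by
\[ D(I)=\dim(I\cap W)+\dim(I\cap W^\perp)-\dim I. \]
So $\mathrm{Lk}^+$ is the join of $\{I\subset A_1: D(I)\ge0\}$ and
$\{I\subset A_2: D(I)>0\}$. A vector in the radical of $V_0$, scaled to lie in
$\varpi^{-1}\Lambda\setminus\Lambda$, shows that $\rho=W\cap W^\perp$ is non-zero
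for some $i$. The corresponding poset is contracted by
\[ I\supset I\cap\rho^\perp\subset(I\cap\rho^\perp)+\rho\supset\rho. \]
Indeed the first two steps do not decrease $D$, and $D(\rho)>0$. Also
$I\cap\rho^\perp\ne0$, since it contains $I\cap W$ and $I\cap W^\perp$.
This proves the claim.

The support of $f$ is cocompact under $P$. As $P$ has open orbits where
$h|_{V_0}$ is non-degenerate, the support is a finite union of orbits.
Write $h$ in blocks $(h_0,x,h')$. The two substitutions
$h_1=h'-x^*h_0^{-1}x$ and $u=h_0^{-1}x$ identify this open set of forms with
$U\times\{(h_0,h_1)\}$. Both preserve the measure by Lemma \ref{linear} (1).
\end{proof}

The part of $H_1(K,\Z_p)$ on which $\tau$ acts by $-1$ has rank $d$. Choose
elements $\theta_1,\dots,\theta_d$ which form a basis of it modulo torsion, and put
\[ \theta=y(\theta_1)\cdots y(\theta_d)\in H^{3d}(\SL_2(O),\Z_p). \]
Let $\cU\subset H^{3d}(\SL_2(O),\Z_p)$ be the group of classes which are rationally
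multiples of $\theta$. Its image in rational cohomology is
$p^{-\epsilon}\Z_p\theta$, where $\epsilon\ge0$ depends only on $(K,\tau)$.

\begin{lemma}\label{wildlift}
Take a $\GL_2(K)$-orbit of pairs $(h,\Lambda)$ with $h$ non-degenerate, and push
its measure (the pull-back of $\mu_{\Herm_2}$, with $R=\F_p$) forward to $\cL_2$.
On each orbit of $\SL_2(K)\times K^*$, the result is a sum of products
$u'\otimes u''$. Here $u'$ is the measure on $\SL_2(K)/\SL_2(O)$ given by a class
in $H^j(\SL_2(O),\F_p)$ with $j\ge3d$. If $j=3d$, this class is the reduction of an
element of $\cU$.
\end{lemma}

\begin{proof}
The stabilizer of a lattice acts on forms through $J=\SL_2(O)\times O^{+*}$.
The measure is given by the class $\mu(1_\Omega)\in H^{4d}(J,\F_p)$, where $\Omega$
is a finite union of open $J$-orbits. The function
$\ori(\det h)^{-2}1_\Omega(h)$ is congruent to $1_\Omega$ modulo $p$, and transforms
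by the character $\ori$. By Lemma \ref{linear} (2), its image under $\mu$ is a lift
$u\in H^{4d}(J,\Z_p)$. The cohomology of $O^{+*}$ is free over $\Z_p$ and lies in
degrees $\le d$. So $u=\sum u'\otimes u''$, with $u''$ running over a basis and
$\deg u'\ge3d$.

Up to index two, the stabilizer in $J$ of $h\in\Omega$ lies in
$\operatorname{SU}(h)$. For this group, $\tau$ takes the standard bundle to its
dual, so it fixes $c_2$. Hence $y(\theta_i)$ vanishes on these stabilizers, and
$y(\theta_i)u=0$ by the projection formula. Thus $y(\theta_i)u'=0$ for all $i$.
If $\deg u'=3d$, Review \ref{chern} (3) shows that $u'\in\cU$.
\end{proof}

\subsection{Split places}
Let $F_v$ be a local field of residue characteristic $\ne p$. Let $J,J'$ be the
stabilizers of two adjacent vertices of the tree $B$ of $\SL_2(F_v)$, and put
$I=J\cap J'$. Smooth measures on $B$ are computed by the exact sequence
\begin{equation}\label{tree}
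H^i(I,R)\to H^i(J,R)\oplus H^i(J',R)\to\Ext^i(\Cc(B),R)\to H^{i+1}(I,R),
\end{equation}
in which the first map is given by corestrictions.

Now suppose $\nrm v\equiv1\bmod p^k$. A choice of root of unity identifies
$H_1(F_v)$ with $\Hom(F_v^*,R)\cong R^2$. Let $G$ be $\SL_2(F_v)$ or $\GL_N(F_v)$,
with diagonal torus $T$ and apartment $\mathfrak a$ (of dimension $1$ or $N$).
The space $Y_v=G\times_T\mathfrak a$ maps properly to the building. Haar measure on
$G/T$ and the orientation of $\mathfrak a$ give a measure on $Y_v$. We multiply it by
a class $\beta\in H^*(T,R)$, and call the result $u(\beta)$.
For $b\in\Hom(F_v^*,R)$ we obtain measures of degree $0$: the measure $u(b)$ for
$\SL_2$, and $u_N(b)=u(b(t_1)\cup\dots\cup b(t_N))$ for $\GL_N$.

\begin{lemma}\label{tame}
\begin{enumerate}
\item We have $y(b)\,u(b)=0$ for all $b$.
\item The push-forward of $u(\ord)$ to $B$ is a unit times the counting measure on the
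vertices of one type.
\item For $R=\F_p$, there is no non-zero smooth measure of negative degree on $B$, and
those of degree $0$ are the push-forwards of the $u(b)$.
\item Let $R=\F_p$, and let $\zeta\in T\subset\GL_N(F_v)$ have order $p$ and distinct
eigenvalues. If $b(\mu_p)=0$, then $u_N(b)$ begins with $N!$ copies of $\mathfrak a$,
each with its orientation multiplied by $b(t_1)\cup\dots\cup b(t_N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over $T$ the standard bundle is $\mathcal E\oplus\mathcal E^{-1}$. We have
$c_1(\mathcal E)=t+\kappa$, where $t\in H^2(T,R)$ and
$\kappa\in H^1(T,R)\otimes H^1(F_v,R(1))$ is the Kummer class. As $c_2=-c_1^2$, the
restriction of $y(b)$ to $T$ is $\pm2t\cup b$. Hence
$y(b)u(b)=\pm2u(t\cup b\cup b)=0$.

(2) The class $\ord$ is the Thom class of the $T$-orbit of a vertex of $\mathfrak a$.
So that vertex receives the volume of $J/(J\cap T)$, which is $\nrm v+1$ up to a unit.

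(3) By \eqref{tree}, the negative degrees vanish. In degree $0$ we have an extension of a
subspace of $H^1(I,\F_p)=\F_p\lambda$ by the line in (2), where $\lambda$ is a ramified
character. The part of $Y_v$ over an open edge consists of two $I$-orbits. They are
exchanged by the Weyl group, which reverses both $\lambda$ and the orientation. So
$u(\lambda)$ has non-zero image in $H^1(I,\F_p)$.

(4) The fixed points of $\zeta$ on $G/T$ form an orbit of the Weyl group, and a small
neighbourhood of each has unit volume. The Weyl group preserves Haar measure. It
multiplies both the orientation and $b(t_1)\cup\dots\cup b(t_N)$ by the sign. The latter
class does not involve the cohomology of $\langle\zeta\rangle$, as $b(\mu_p)=0$.
\end{proof}

\subsection{An inert place}
Let $F_q$ be a local field with uniformizer $\varpi_q$, such that $\nrm q$ has order $m$
modulo $p$. Put $N=\max(m,2)$ and $\cG=\GL_N(F_q)/\varpi_q^\Z$. Let $\cT$ be the Tits
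complex. Its term of degree $j$ is $\bigoplus_P\Ind_P^{\cG}R$, where $P$ runs over the
standard parabolic subgroups with $j+1$ blocks. The terms belonging to subgroups of $P$
form a subcomplex $\cT_P$. Let $\chi=|\det|^{-2}:\cG\to\F_p^*$; it is trivial exactly
when $m\le2$.

\begin{lemma}\label{inert}
Let $m\ge3$ and $R=\F_p$, and let $P$ be the parabolic subgroup of type $(2,m-2)$. Then
$\Hom(\cT\otimes\chi,\F_p)\to\Hom(\cT_P\otimes\chi,\F_p)$ is injective.
\end{lemma}

\begin{proof}
We have $\Hom(\chi,\F_p)=0$. So it suffices to show that
\[ \Ext^*_{\cG}(\Ind_{P'}^{\cG}\chi,\F_p)=H^*(M',\chi^{-1}\delta_{P'}) \]
vanishes for every proper $P'\ne P$. Here $M'$ is the Levi subgroup, with blocks of sizes
$n_i<m$, and $\delta_{P'}$ is the modulus character. The subgroup of $M'$ on which all
$|\det_i|$ are $1$ is $\F_p$-acyclic. Indeed it acts on its building with a polysimplex
as quotient, and with stabilizers of pro-order prime to $p$. The quotient of $M'$ by this
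subgroup is abelian. Hence the cohomology vanishes unless $\delta_{P'}=\chi$.
The exponents of $|\det_i|$ and $|\det_{i+1}|$ in $\delta_{P'}$ differ by $n_i+n_{i+1}$.
So $\delta_{P'}=\chi$ forces two blocks. The exponents are then $n_2$ and $-n_1$, whence
$n_1=2$.
\end{proof}

Let $\cT_2=[R\to C_c(\mathbb P^1(F_q))]$ be the Tits complex of $\SL_2(F_q)$. It is
isomorphic to $\Cc(B)$, and $\operatorname{RHom}(\cT_2,R)$ is obtained from the same
complex over $\Z_p$ by extension of scalars. A complex of $\Z_p$-modules is the sum of its
cohomology groups. We can therefore choose maps
\[ \aug:\Hom(\cT_2,R)\to R, \]
compatible for $R=\Z_p$ and all $R=\Z/p^k$, which take the value $1$ on the counting measure
on the vertices of either type. By averaging over $F_q^*/F_q^{*2}$ we make them invariant
under $\GL_2(F_q)$.

\begin{lemma}\label{aug}
\begin{enumerate}
\item Let $\pi:\cT_2\to\Z_p$ be the projection onto degree $0$. Then $\aug(\pi)$ generates
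$(\nrm q-1)\Z_p$.
\item If $m\ge3$, then $\Ext^j(\cT_2,\F_p)=0$ for $j\ne0$, and $\aug$ is injective on
$\Hom(\cT_2,\F_p)$.
\item Suppose $\nrm q\not\equiv1\bmod p^k$. If a non-zero $\GL_2(F_q)$-invariant element of
$\Hom(\cT_2,\F_p)$ lifts to $\Z/p^k$, then $\aug$ does not vanish on it.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{tree}, $\Hom(\cT_2,\Z_p)\cong\Z_p\oplus\Z_p/(\nrm q+1)$, and $\aug$ is the first
projection. The quotient of this group by $\pi$ is
$\Ext^1(C_c(\mathbb P^1(F_q)),\Z_p)$. This is $H^1$ of the torus with coefficients in the
modulus character, namely $\Z_p/(\nrm q^2-1)$. This gives (1). Part (2) follows from
\eqref{tree}, as $J$ and $J'$ have pro-order prime to $p$. In (3), the map
$H^1(I,\Z/p^k)\to H^1(I,\F_p)$ is zero. So the element is a combination of the two counting
measures, and by invariance it is a multiple of their sum.
\end{proof}

\section{Global field}

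Until the end of \S\ref{sect:nonvan}, $F$ is totally imaginary of degree $2r$, and all its
$g$ completions above $p$ are isomorphic to a field $K$ as in \S\ref{sect:wild}. Thus $r=gd$.
Put $E=F(\mu_p)$ and $m=[E:F]$. Fix a prime $q\nmid p$ of $F$ which is inert in
$F(\mu_{p^\infty})$. Then $\nrm q^j-1$ has the same $p$-part as $w_j(F)$, and $\nrm q^m-1$ has
the same $p$-part as $|\mu(E)|$. Let $\Sigma_0$ consist of $q$ and the places above $p$.
Let $\WK$ be the $p$-part of the wild kernel of $F$. Moore's exact sequence gives
\begin{equation}\label{moore}
\ord_p|K_2(O_F)|=\ord_p\bigl(|\WK|\cdot|\mu(K)|^g/w_1(F)\bigr).
\end{equation}
We always take $k$ large. For $j=-1,2$, the group $H^1(F(\mu_{p^k})/F,R(j))$ vanishes, so
\begin{equation}\label{inj}
H^1(F,R(j))\to H^1(F(\mu_{p^k}),R(j))\quad\text{is injective.}
\end{equation}

\subsection{Auxiliary primes}
Fix $y_0\in H^1(O_F[1/p],\Z_p(2))$ which is part of a basis modulo torsion. Applying
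\eqref{inj} to $p^{k-1}y_0$, we see that $y_0\bmod p$ is non-trivial over $F(\mu_{p^k})$.

\begin{lemma}\label{primes}
There are a set $Q$ of bounded cardinality, consisting of primes split in $F(\mu_{p^k})$, and
characters $b_v\in\Hom(F_v^*,R)$ for $v\in Q$, non-zero modulo $p$, with the following
properties. Put $\Sigma=\Sigma_0\cup Q$.
\begin{enumerate}
\item The class $y_0$ is non-zero in $H^1(F_v,\F_p(2))$ for all $v\in Q$.
\item The kernel of $H^2(O_{F,\Sigma_0},R(2))\to H^2(O_{F,\Sigma},R(2))$ is $\WK$.
\item The class number of $O_{E,\Sigma}$ is prime to $p$, and the map
\[ (O_{E,\Sigma}^*/\mu(E))\otimes\F_p\to
\bigoplus_{w|p}(K^*/K^1)\otimes\F_p\ \oplus\bigoplus_{w|v\in Q}\F_p \]
is bijective. Here the component at $w|v$ is given by $b_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{tate}, $\WK$ is the group of classes in $H^2(O_{F,\Sigma_0},R(2))$ which vanish at the
places of $\Sigma_0$. So it contains the kernel in (2). By Poitou-Tate duality, equality holds
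if no non-zero class in $H^1(O_{F,\Sigma},R(-1))$ vanishes at all places of $\Sigma$. For
$Q=\emptyset$ there are $|\WK|$ classes which vanish there. By \eqref{inj} and Chebotarev's
theorem, we can remove any non-zero one by adding a prime which satisfies (1). After boundedly
many steps (2) holds, and it continues to hold when $Q$ grows. We put $b_v=\ord$ at these primes.

Put also $b_v=\ord$ for $v\notin\Sigma$. Then (3) says that
\[ \iota:(E^*/\mu(E))\otimes\F_p\to
\bigoplus_{w|p}(K^*/K^1)\otimes\F_p\ \oplus\bigoplus_{w\nmid pq}\F_p \]
is bijective. At present $\iota$ does not depend on $k$. The $\Sigma_0$-units of $E$ modulo
torsion have the character of $r+g$ copies of the regular representation of $\Gal(E/F)$, and so
does the first summand. Hence on each eigenspace the kernel and cokernel of $\iota$ have the
same finite dimension.

Suppose that on some eigenspace we have $\xi\ne0$ in the kernel, and a functional $\psi\ne0$ on
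the cokernel. By Kummer theory and class field theory, they define cyclic extensions of $E$ of
degree $p$. Neither lies in $E(\mu_{p^k})$: the first because $\xi\ne0$, the second because $q$
splits in it. A group is not a union of three normal subgroups of index $p\ge3$. So there is a
prime $v$, split in $F(\mu_{p^k})$, above which $\xi$, $\psi$ and $y_0$ are all non-trivial.
Add $v$ to $Q$, with $b_v\equiv\ord+x\lambda\bmod p$, where $\lambda$ is ramified and
$x\in\F_p^*$. On each eigenspace, this changes $\iota$ by $x$ times a map of rank at most one.
On the eigenspace of $\xi$ the kernel becomes smaller. On each other eigenspace it becomes larger
for at most one value of $x$. As $m-1<p-1$, some $x$ decreases the total dimension of the kernel.
We repeat this until $\iota$ is bijective.
\end{proof}

\subsection{The system attached to $\SL_2$}
We start with a general construction for $G=\GL_N$. Let $X$ be the quotient of $G(F\otimes\R)$ by
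a maximal compact subgroup, so $\dim X=rN^2$. Let $Y$ be a proper cocompact $G(\A_f^q)$-space.
The group $G(F)$ acts freely and properly on $X\times Y\times\cG$, and $\cG$ acts on the right on
\[ \cW=G(F)\bs(X\times Y\times\cG). \]
Adding the Borel-Serre boundary \cite{bs} to $X$ makes $\cW$ compact. For a standard parabolic
subgroup $P$, let $\overline\cW_P$ be the union of the closed faces which belong to conjugates of
$P$. Then $\Cc(\cW)$ is the total complex formed from the cochains of the $\overline\cW_P$.
Sending a point $(x,y,\gamma')$ of the face of $\gamma P\gamma^{-1}$ to $\gamma^{-1}\gamma'$ defines
an equivariant map $\overline\cW_P\to P(F_q)\bs\cG$. Pull-back along these maps gives a morphism
\[ \eta:\cT\to\Cc(\cW). \]
A measure of degree $j$ on $X\times Y$, together with Haar measure on $\cG$, gives a measure $\mu$
on $\cW$, and hence an element $\mu\eta\in\Ext^j_{\cG}(\cT,R)$. It does not change if we push the
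measure forward along a proper equivariant map $Y\to Y'$. The same construction applies to $\SL_2$,
to Levi subgroups, and to $S$-arithmetic subgroups in place of $G(F)$.

Let $\Lambda$ be an $O_F$-lattice in $F^2$, and let $\Gamma\subset\SL_2(F)$ be the stabilizer of
all $\Lambda_v$ with $v\notin Q\cup\{q\}$. Write $\mathbb H$ for hyperbolic $3$-space.
For $\alpha\in H^{3r}(\Gamma,R)$ and $\beta=(\beta_v)\in\prod_{v\in Q}H_1(F_v)$, the product of the
orientation, the $u(\beta_v)$ and $\alpha$ is a measure of degree $0$ on the $\Gamma$-space
$\mathbb H^r\times\prod_{v\in Q}Y_v$. We define
\[ \Phi(\beta;\alpha)=\aug(\mu\eta)\in R. \]

\begin{lemma}\label{volume}
Let $Q=\emptyset$. There is a constant $c\in\Q^*$, independent of $F$, and an element
$z\in\bigwedge^rK_3(F)\otimes\Q$ with the following properties. Up to a power of $2$, $z$ is
$c^r\zeta_F^*(-1)/\Reg(F)$ times a generator of $\bigwedge^r(K_3(F)/\mathrm{torsion})$.
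For $a_i\in H_1(O_{F,\Sigma_0},\Z_p)$ we have, up to a $p$-adic unit,
\[ \Phi(y(a_1)\cdots y(a_r))=w_1(F)w_2(F)\,\langle a_1\wedge\dots\wedge a_r,z\rangle. \]
\end{lemma}

\begin{proof}
Over a field of characteristic zero, $\Hom(\cT_2,1)$ is spanned by $\pi$. So
$\mu\eta=\langle\alpha,\xi\rangle\pi$ for a class $\xi\in H_{3r}(\Gamma,\Q)$ which is independent of
$\alpha$ and of the field. Take for $\alpha$ the volume form of $\mathbb H^r$. Since $\cW$ has finite
volume, integration extends $\mu$ equivariantly to the de Rham complex of the compactification. So
$\langle\alpha,\xi\rangle$ is the volume of $\cW$. This is the volume of $\SL_2(O_q)$ times that of
$\SL(\Lambda)\bs\mathbb H^r$, up to a power of $2$.

The first factor is $w_2(F)$ up to a $p$-adic unit. The second is $|D_F|^{3/2}\zeta_F(2)$ times the
$r$-th power of an absolute constant, up to a power of $2$ \cite{borel2}. By the functional equation
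we may replace $|D_F|^{3/2}\zeta_F(2)$ by $|\zeta_F^*(-1)|$ here.

Now $H_*(\SL(F),\Q)$ is the free graded commutative algebra on the groups $K_i(F)\otimes\Q$, $i\ge2$.
Let $z$ be the component of $\xi$ in $\bigwedge^rK_3(F)\otimes\Q$, divided by the volume of
$\SL_2(O_q)$. The volume form of each factor $\mathbb H$ is a fixed multiple of the regulator class.
These classes and the $y(a_i)$ are restrictions of primitive stable classes of degree $3$. So products
of $r$ of them are evaluated on $\xi$ through this component. The two formulas follow, using Lemma
\ref{aug} (1). The constant $c$ is rational, as one sees by taking $r=1$.
\end{proof}

For $v|p$ we identify $\SL(\Lambda_v)$ with $\SL_2(O)$. Let $\theta_p\in H^{3r}(\Gamma,R)$ be the product
of the $g$ classes $\theta$.

\begin{proposition}\label{kolyvagin}
For each large $k$, choose $Q$ and $b$ as in Lemma \ref{primes}, a lattice $\Lambda$, and any tuple
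$\beta$. Along a subsequence, $\Phi(b;\theta_p)$ and $\Phi(\beta;\theta_p)$ converge to elements
$a,a'\in\Z_p$ such that $a'\in a\Z_p$ and
\[ \ord_p a=\delta(F)+g\ord_p|\mu(K)|+r\ord_p c. \]
\end{proposition}

\begin{proof}
We may assume that $n=|Q|$ is constant. Put $H_k=H_1(O_{F,\Sigma})$, and let $s_v\in H_k$ be the image
of $\ord\in H_1(F_v)$. The localization sequence gives an exact sequence
\[ R^n\overset{s}{\to}H_k\to H_1(O_{F,\Sigma_0})\to0, \]
and $|\ker s|=|\WK|$ by Lemma \ref{primes} (2). By Review \ref{chern} (2), the last group is the sum of
$\Hom(K_3(F)/\mathrm{torsion},R)\cong R^r$ and a group of bounded order. The group
$H^2(O_{F,\Sigma},R(2))$ is the sum of $R^n$ and a group of bounded order. Hence
$H_k=R^{r+n}\oplus B_k$ with $|B_k|$ bounded.

An element of bounded order has image tending to $0$ under any linear map to $R$. So, by compactness, we
obtain along a subsequence the following limits:
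\begin{itemize}
\item a module $H=\Z_p^{r+n}$, with maps $H_v=\Z_p^2\to H$ for $v\in Q$, and with the images of the $r$
elements $\theta_i$ at the places above $p$;
\item a surjection $\mathrm{pr}:H\to\Hom(K_3(F),\Z_p)$;
\item a linear form $\Phi$ on $\bigotimes_{v\in Q}H_v\otimes\bigwedge^rH$.
\end{itemize}
The $s_v$ span a subgroup of index $|\WK|$ in $\ker(\mathrm{pr})$. Indeed, the projection of $s$ to
$R^{r+n}$ has kernel of bounded order. That kernel is therefore killed by the component of $s$ in $B_k$,
so it is $\ker s$.

\emph{Step 1.} We claim that $\Phi(\beta;\alpha)=\omega(\bigwedge_v\beta_v\wedge\alpha)$ for all $\beta$ and
$\alpha$, with one linear form $\omega:\bigwedge^{r+n}H\to\Q_p$. By Lemma \ref{tame} (1), $\Phi(\beta;\alpha)$
vanishes when $\alpha$ is divisible by some $\beta_v$. By polarization,
\begin{equation}\label{rel}
\Phi(\dots,x,\dots;x'\wedge\alpha')=-\Phi(\dots,x',\dots;x\wedge\alpha')\qquad(x,x'\in H_v).
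\end{equation}
In particular there is an $\omega$ for which the claim holds when $\beta=(s_v)$. Let $\Psi$ be the difference
of the two sides; it satisfies the same relations as $\Phi$. Complete $s_v$ to a basis $s_v,f_v$ of $H_v$.
Let $\beta$ have entries $f_v$ for $v$ in a non-empty set $I$, and $s_v$ elsewhere. By \eqref{rel} and
induction on $I$, the $r$-form $\Psi(\beta;-)$ kills all the $s_v$, and also the $f_v$ with $v\in I$.
By Lemma \ref{primes} (1), $\mathrm{pr}(f_v)\ne0$. So these vectors span a subspace of $H\otimes\Q_p$ of
codimension less than $r$, and $\Psi(\beta;-)=0$.

\emph{Step 2.} We claim that the $b_v$ and the $\theta_i$ form a basis of $H$. If not, then for some large $k$
there is $x\in H^1(O_{F,\Sigma},R(2))$, of order $p^k$, on which they all take values in $pR$.
The non-zero class $p^{k-1}x$ is the image of the reduction $\bar x\in H^1(O_{F,\Sigma},\F_p(2))$, and
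$b_v(\bar x)=0$ for $v\in Q$.

At $v|p$, the minus part of $H^1(K,R(2))$ under $\tau$ is the sum of a copy of $R^d$, with coordinates $\theta_i$,
and a group of bounded order. So the minus part of $p^{k-1}x_v$ vanishes. As $\tau$ acts trivially on
$H^0(K,\Q_p/\Z_p(2))$, the minus part of $H^1(K,\F_p(2))$ injects into $H^1(K,R(2))$. Hence $\bar x_v$ is fixed by
$\tau$. This means that it lies in the image of $K^1\otimes\mu_p$.

By Lemma \ref{primes} (3), the restriction of $\bar x$ to $E$ is then the Kummer class of a root of unity.
So it dies over $F(\mu_{p^k})$, and $p^{k-1}x=0$ by \eqref{inj}. This is a contradiction.

\emph{Step 3.} By Steps 1 and 2, $a$ generates the image of $\omega$, and $a'\in a\Z_p$. Choose
$\alpha\in\bigwedge^rH$ such that $\mathrm{pr}(\alpha)$ is a generator. Up to a unit, $\Phi(s;\alpha)$ equals
$a|\WK|$. By Lemma \ref{tame} (2) and Lemma \ref{volume}, it also equals
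$w_1(F)w_2(F)c^r\zeta_F^*(-1)/\Reg(F)$ up to a unit. We conclude by \eqref{moore}.
\end{proof}

\subsection{Non-vanishing modulo $p$}\label{sect:nonvan}

\begin{proposition}\label{nonvan}
Let $k$ be large, and let $Q$ be as in Lemma \ref{primes}. Then there are a lattice $\Lambda$, a tuple $\beta$, and
classes $u_v\in\cU$ for $v|p$, such that $\Phi(\beta;\prod_{v|p}u_v)$ is a unit.
\end{proposition}

\begin{proof}
We work with coefficients in $\F_p$, and with $G=\GL_N$, where $N=\max(m,2)<p$. Put
\[ Y=\prod_{v|p}Y_K\times\prod_{v\in Q}Y_v\times\cL^\Sigma, \]
where $\cL^\Sigma$ is the set of $O_{F,\Sigma}$-lattices in $F^N$. We use the measure of \S\ref{sect:wild} on $Y_K$,
the measure $u_N(b_v)$ on $Y_v$, and the counting measure on $\cL^\Sigma$. The resulting measure $\mu$ on $\cW$ has
degree $-rN^2+gdN^2=0$.

The character $\prod_{v\nmid p\infty}|\det|_v^{-2}\bmod p$ is trivial on $G(F_v)$ for $v\in Q$. It is trivial on
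$G(F)$, by the product formula and because $\mu_p\subset K$. So it defines a function on $\cW$, which transforms by
$\chi$. Multiplying $\eta$ by this function and composing with $\mu$, we get
\[ \varphi:\cT\otimes\chi\to\F_p. \]

\emph{Step 1: $\varphi\ne0$.}
Suppose first that $m\ge2$. Identify $F^N$ with $E$. Let $T\subset G$ be the torus defined by $E^*$, and let
$\zeta\in E$ be a primitive $p$-th root of unity. Let $\Pi\subset\cG$ be generated by $\zeta$. As $E_q$ is a field,
$\Pi$ acts freely on $P(F_q)\bs\cG$ for every proper $P$. Hence $\cT^{t\Pi}=\F_p^{t\Pi}$, and $\Pi$ has no fixed point
on the boundary of $\cW$.

A fixed point in $\cW$ yields an element of $G(F)$ of order $p$ with the same characteristic polynomial as $\zeta$.
Such an element is conjugate to $\zeta$ in $G(F)$. Therefore
\[ \cW^\Pi=E^*\bs(X^\zeta\times Y^\zeta\times E_q^*/\varpi_q^\Z), \]
and this space is compact. The lattices fixed by $\zeta$ are the fractional ideals of $O_{E,\Sigma}$. Their norms are
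$1$ modulo $p$, so our function is $1$ on $\cW^\Pi$, if we take $O_{E,\Sigma}$ as base point.

Apply \S\ref{sect:fixed} to the space $\mathcal X=X\times Y\times\cG$. Here $\Gamma=E^*$, and the group $\Pi'$ of order
$p$ is generated by the element acting as $\zeta$ on the left and $\zeta^{-1}$ on the right. The natural map
\[ (\Cc(\mathcal X)^{t\Pi'})_{hE^*}\to(\Cc(\mathcal X)_{hG(F)})^{t\Pi} \]
commutes with the measures and with restriction to fixed points. So $\varphi^{t\Pi}(1)\in\hat H^0(\Pi,\F_p)$ is the mass
of $\cW^\Pi$ for the measure $\mu^{(0)}$.

By the examples in \S\ref{sect:fixed}, Lemma \ref{wildfixed} and Lemma \ref{tame} (4), the factors of $\mu$ begin with
measures whose degrees add up to $-rN+gdN=0$. So $\mu^{(0)}$ is a non-zero multiple of their product. Let $h$ be the class
number of $O_{E,\Sigma}$. We find that the mass is a non-zero multiple of $h\,2^{(N-1)g}(N!)^{|Q|}$ times the mass of
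\begin{equation}\label{torus}
O_{E,\Sigma}^*\bs\Bigl(\R^{rm}\times\prod_{w|p}\nrm K^*\times\prod_{w|v\in Q}\R\times E_q^*/\varpi_q^\Z\Bigr).
\end{equation}
Here the factor $\R$ at $w|v$ carries its orientation multiplied by $b_v$.

The group $\mu(E)$ acts only on the last factor of \eqref{torus}. The quotient of that factor by $\mu(E)$ has unit volume,
by the choice of $q$. We have $\nrm K^*=K^*/K^1\cong\Z\times O^{+*}$. By Lemma \ref{linear} (4), the push-forward of its
measure to $\Z$ is given by a product of classes which form a basis of $H^1(O^{+*},\F_p)$. So the mass of \eqref{torus} is, up
to a unit, the product of two numbers. One is the number of orbits of $O_{E,\Sigma}^*$ on $\prod_{w|p}\Z$. The other is the value
of the product of these classes and the $b_v$ on the fundamental class of the stabilizer (modulo torsion). This product is the
determinant of the map in Lemma \ref{primes} (3), in suitable bases. Hence $\varphi\ne0$.

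If $m=1$, take $\zeta$ to be the diagonal matrix with entries a primitive $p$-th root of unity and $1$, and let $T$ be the
diagonal torus. Now $\Pi$ has two fixed points on $\mathbb P^1(F_q)$, and $\cW^\Pi$ has two ends. The logarithm of the ratio of
the adelic norms of the two coordinates is a proper map $\cW^\Pi\to\R$. On fixed points, $\eta$ is the pull-back of
$\Cc(\R)=[\F_p\to\F_p^2]$ by this map. The element $\gamma=\operatorname{diag}(\varpi_q,1)$ acts on $\R$ by a non-zero translation.
Take homotopy coinvariants of $\varphi^{t\Pi}$ under $\gamma^\Z$, and evaluate on $1\in H^0(\R/\gamma^\Z)$. We obtain the mass of
the compact space $\cW^\Pi/\gamma^\Z$. By the same computation, this is a non-zero multiple of the square of the mass of
\eqref{torus}. So again $\varphi\ne0$.

\emph{Step 2: passage to the Levi subgroup.}
Let $M=\GL_2\times\GL_{N-2}$. If $m\le2$, then $M=G$. In that case we put $\varphi_M=\varphi$, and we push the measure on $Y_K$
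forward to $\cH\times\cL_2$ by taking the smallest lattice of each chain. We also push the measures on the $Y_v$ forward to the
buildings.

Let $m\ge3$, and let $P=MU$. By Lemma \ref{inert}, $\varphi$ is non-zero on $\cT_P\otimes\chi$. Up to sign, this restriction is
obtained by our general construction from the open face
\[ P(F)\bs\bigl(U(F\otimes\R)\times X_M/A_P\times Y\times\cG\bigr), \]
with its boundary orientation. Here $A_P\cong\R_{>0}$ acts by the geodesic action. Only the action of $P(F)$ on $Y$ matters now.
So we may replace each $Y_K$ by $U(K)\times Y'$ as in Lemma \ref{wildpar}, and each $Y_v$ by the building $B_v$.
Put $Z=\prod_{v\in Q}B_v\times\cL^\Sigma\times\cG$ and $U^p=U(\A_f^p)$. The morphism $\eta$ is pulled back along the proper map
\[ \rho:U(F)\bs\bigl(U(F\otimes\R)\times U(F\otimes\Q_p)\times Z\bigr)\to U^p\bs Z, \]
the remaining factors being left unchanged. So we may push the measure forward along $\rho$. The result is the composite
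\[ \Cc(U^p\bs Z)\to\Cc(Z)_{hU(F)}\to\Cc(Z)_{U^p}\to\F_p. \]
The first arrow is $\rho^*$, followed by the measure on $U(F\otimes\R)\times U(F\otimes\Q_p)$. The last arrow is the measure of $Z$.
It factors through the exact functor of $U^p$-coinvariants, because it is smooth.

The composite of the first two arrows respects the filtration by skeleta, and each graded piece of its source and target lies in a
single degree. So it is a map of cellular cochain complexes. On a cell with stabilizer $U_0\subset U^p$, it is multiplication by the
mass of
\[ (U(F)\cap U_0)\bs\bigl(U(F\otimes\R)\times U(F\otimes\Q_p)\bigr), \]
and this mass is inversely proportional to the volume of $U_0$. Thus, up to a constant, the map is the inverse of integration along
the $U^p$-orbits. In particular the push-forward measure is a product over the places. At $v\in Q$ we get a smooth measure of degree
$0$ on $U(F_v)\bs B_v$, which is the building of $M(F_v)$. (The modulus character is trivial modulo $p$ at $v$.) Outside $\Sigma$ we get
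a weighted counting measure, and at $q$ an invariant measure on $U(F_q)\bs\cG$.

It follows that the restriction of $\varphi$ to $\cT_P\otimes\chi$ arises by parabolic induction from a morphism $\varphi_M$ which is
attached in the same way to $M$, $X_M/A_P$ and these local measures. Hence $\varphi_M\ne0$.

\emph{Step 3: passage to $\SL_2$.}
Put $M''=\G_m\times\GL_{N-2}$. The isogeny $\SL_2\times M''\to M$ has degree $2$. On local points and on $\Sigma$-arithmetic groups, its
kernel and cokernel are finite $2$-groups. So the restriction of $\varphi_M$ to $\SL_2(F_q)\times M''(F_q)$ is still non-zero. Moreover,
up to coverings of $2$-power degree, the space defining it is a finite disjoint union of products of a space for $\SL_2$ and a space for
$M''$.

On each of these the measure is a sum of product measures. At $v\in Q$ this is the K\"unneth formula. At $v|p$ we push forward to the pair
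of lattices $(\Lambda\cap V_0,\Lambda\cap V_1)$ and apply Lemma \ref{wildlift}. The weights and the function $\chi$ depend only on the factor
$M''$.

Thus $\varphi_M$ is a linear combination of external products $\varphi'\boxtimes\varphi''$. Up to conjugation by $\GL_2(F_q)$, each
$\varphi'\in\Ext^j(\cT_2,\F_p)$ is the morphism $\mu\eta$ attached to some lattice $\Lambda$, to classes $u'_v$ of degree at least $3d$ at the
places $v|p$, and to smooth measures on the trees at the places $v\in Q$. The latter have degree at least $0$, by Lemma \ref{tame} (3).
So $j\ge0$, with equality only if all these degrees are minimal.

Only $j=0$ contributes. For $m\ge3$ this is Lemma \ref{aug} (2). For $m\le2$ it holds because
$\varphi''\in H^{-j}(F_q^*/\varpi_q^\Z,\F_p)$. By Lemmas \ref{wildlift} and \ref{tame} (3), each contributing $\varphi'$ is then the reduction
modulo $p$ of the morphism which defines some $\Phi(\beta;\prod u_v)$, with $u_v\in\cU$.

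It remains to find such a $\varphi'$ with $\aug(\varphi')\ne0$. For $m\ge3$, any non-zero one will do, by Lemma \ref{aug} (2). For $m\le2$,
$\varphi$ is a $\GL_2(F_q)$-invariant linear combination of the $\varphi'$, and we apply Lemma \ref{aug} (3).
\end{proof}

\begin{theorem}\label{special}
There is a rational number $e(K)$ such that $\delta(F)=[F:\Q]\,e(K)$ for every totally imaginary field $F$ all of whose completions above $p$
are isomorphic to $K$.
\end{theorem}

\begin{proof}
For each $k$ take $\Lambda$, $\beta$ and $u_v$ from Proposition \ref{nonvan}, and apply Proposition \ref{kolyvagin}. The torsion in
$H^{3d}(\SL_2(O),\Z_p)$ is finite, so it does not affect limits. Each $u_v$ lies rationally in $p^{-\epsilon}\Z_p\theta$. Hence
$\ord_pa\le\ord_pa'\le g\epsilon$.

On the other hand, $\cU$ contains a class $u$ which is rationally equal to $p^{-\epsilon}\theta$, and $\Phi(b;\prod_{v|p}u)$ is integral.
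Hence $\ord_pa\ge g\epsilon$. We obtain
\[ \delta(F)=g\bigl(\epsilon-\ord_p|\mu(K)|\bigr)-r\ord_pc, \]
and both $g$ and $r$ are proportional to $[F:\Q]$.
\end{proof}

\subsection{Artin formalism}
Let $L/\Q$ be a finite Galois extension with group $G$. Let $S$ be a finite set of primes containing $p$ and the ramified primes.
The regulator takes values in $Y_L\otimes\R$, where $Y_L$ is the part of $\bigoplus_{L\to\C}2\pi i\Z$ fixed by complex conjugation.
For a $\Z[G]$-lattice $\sX$, let $\Reg(\sX)$ be the covolume of $(\sX\otimes K_3(L))^G$ relative to $(\sX\otimes Y_L)^G$. Put
\[ \lambda(\sX)=\frac{|L_S^*(\sX,-1)|\cdot|H^0(\Q,\sX\otimes\Q_p/\Z_p(2))|}
{|H^2(\Z[1/S],\sX\otimes\Z_p(2))|\cdot\Reg(\sX)}. \]
The following is known (cf. \cite{burns}).

\begin{lemma}\label{artin}
Some power of $\lambda(\sX)$ is rational. The number $\delta(\sX)=\ord_p\lambda(\sX)$ is an additive function of the character of $\sX$, and
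$\delta(\Z[G/H])=\delta(L^H)$.
\end{lemma}

\begin{proof}
The last assertion follows from Review \ref{chern} (2) and the localization sequence. As $p$ is odd, $Y_L\otimes\Z_p$ is projective and
$R\Gamma(O_{L,S},\Z_p(2))$ is perfect over $\Z_p[G]$. Choose a $G$-map $\iota:Y_L\to K_3(L)$ which is a rational isomorphism. It lifts to a
morphism $Y_L\otimes\Z_p[-1]\to R\Gamma(O_{L,S},\Z_p(2))$, whose cone $D$ is perfect with finite cohomology.

Up to a rational $p$-adic unit, $\lambda(\sX)$ is the product of three numbers. They are $|L_S^*(\sX,-1)|$, the inverse of the absolute
determinant of $\mathrm{reg}\circ\iota$ on $(\sX\otimes Y_L)^G\otimes\R$, and the quotient $|H^1|/|H^2|$ for $\sX\otimes^{\mathbb L}_GD$.
Each is a multiplicative function of $\sX\otimes\Q$. For the third this holds because projective $\Z_p[G]$-modules are determined by their
characters, so that the class of $D$ is a difference of classes of cones of endomorphisms of projective modules. Rationality now follows from
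Borel's theorem and Artin induction.
\end{proof}

\begin{lemma}\label{enlarge}
Suppose that $L$ is totally imaginary. There is a Galois extension $L'/\Q$ containing $L$, in which the places of $L$ above $p$ split
completely, with the following property. If an element of $\Gal(L'/\Q)$ commutes with a non-trivial element of a decomposition group at
$v\in\{p,\infty\}$, then its image in $G$ lies in a decomposition group at $v$.
\end{lemma}

\begin{proof}
We can treat each $v$ separately and take the compositum. Let $D\subset G$ be the decomposition group of a place $w|v$, and let $v_0$ be the
place of $L^D$ below $w$. By weak approximation and Krasner's lemma, there is an extension $L_1/L^D$ of degree $|D|$ which has completion $L_w$
at $v_0$, and in which all other places above $p$ and $\infty$ split completely. Let $L'$ be the Galois closure of $LL_1$. It has the same
completions as $L$ at $p$ and $\infty$. Let $D'\cong D$ be a decomposition group above $w$.

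The embeddings of $L_1$ in $L'$ are fibred over $G/D$. An element $1\ne\sigma\in D'$ acts non-trivially on the fibre over the base point. It acts
trivially on every other fibre which it preserves. So an element commuting with $\sigma$ fixes the base point.
\end{proof}

\subsection{Main result}
We can now prove Theorem \ref{main}, which we restate.

\begin{theorem}\label{main2}
If $p$ is admissible for the number field $F$, then $\delta(F)=0$.
\end{theorem}

\begin{proof}
Let $K$ be the completion at $p$ of the Galois closure of $F(\mu_p)$. It has an involution $\tau$ inverting $\mu_p$. If $K/K^\tau$ is ramified,
we adjoin the unramified quadratic extension of $K^\tau$, and let $\tau$ act non-trivially on it. Then $K$ is Galois over $\Q_p$ and satisfies the
assumptions of \S\ref{sect:wild}.

Choose a totally real field $F'$ with $F'\otimes\Q_p\cong F\otimes\Q_p$, and an imaginary quadratic field $F''$ in which $p$ splits. Choose a Galois
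extension $L/\Q$ containing $F$, $F'$ and $F''$, whose completions above $p$ are isomorphic to $K$. Write $[F]$ for the permutation character of $F$,
and $r_2$ for the number of its complex places. The virtual character
\[ \rho=[F]-[F']+r_2\bigl(2[\Q]-[F'']\bigr) \]
vanishes on all decomposition groups at $p$ and at $\infty$. In particular $\rho(1)=0$.

Let $L'$ be as in Lemma \ref{enlarge}. If $\rho(\gamma)\ne0$ for $\gamma\in\Gal(L'/\Q)$, then $\langle\gamma\rangle$ meets all these decomposition groups
trivially. The characteristic function of the conjugates of the generators of $\langle\gamma\rangle$ is a rational combination of characters induced from
trivial characters of subgroups of $\langle\gamma\rangle$. Therefore $\rho=\sum a_i[F_i]$ with $a_i\in\Q$, where each $F_i$ is totally imaginary and has all
its completions above $p$ isomorphic to $K$. By Lemma \ref{artin} and Theorem \ref{special},
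\[ \delta(\rho)=e(K)\sum a_i[F_i:\Q]=e(K)\rho(1)=0. \]
Finally $\delta(F')=\delta(\Q)=0$ by \cite{wiles}, and $\delta(F'')=0$ by \cite[Corollary 2.6]{bjg}. Hence $\delta(F)=0$.
\end{proof}

Corollary \ref{cor} follows from the next lemma. (For a square-free discriminant, the inertia groups at odd primes have order at most two.)

\begin{lemma}\label{adm}
Let $e$ be the ramification index of the odd prime $p$ in the Galois closure $\tilde F$ of $F$. Then $p$ is admissible for $F$ if the $2$-part of $e$ divides
$p-1$, or if $[F:\Q]\le7$.
\end{lemma}

\begin{proof}
In the first case, a Sylow $2$-subgroup of the inertia group of $\tilde F(\mu_p)$ maps isomorphically onto that of $\Gal(\Q(\mu_p)/\Q)$. Its element of order two
has the required property.

If $[F:\Q]\le7$, there remains the case where $p\equiv3\bmod4$ and the $2$-part of $e$ is $4$. A Sylow $2$-subgroup $D_2$ of the decomposition group in
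$\Gal(\tilde F/\Q)\subset S_7$ is then metacyclic and non-abelian. It lies in the product of a dihedral group of order $8$ and $\Z/2$. So it is dihedral of order $8$,
and is generated by involutions. If $\sqrt{-p}\notin\tilde F_w$, then $\Gal(\tilde F_w(\mu_p)/\tilde F_w)$ has even order, and we are done. Otherwise this group has
odd order, and some involution in $D_2$ moves $\sqrt{-p}$. That involution lifts to an involution of $\tilde F_w(\mu_p)$.
\end{proof}

We end with tori. Let $T$ be a torus over a number field $F$, with cocharacter group $X(T)$. We use the groups $K^T(O_F)$ and $W^T(F)$ of \cite{yama}, and put
$\Reg(T)=\Reg(\Ind_F^{\Q}X(T))$.

\begin{corollary}\label{tori}
Suppose that $T$ admits a motivic interpretation in the sense of \cite{yama}, and that $p$ is admissible for a splitting field of $T$. Then
\[ |L_F^*(X(T),-1)|=\frac{|K^T(O_F)|}{|W^T(F)|}\Reg(T) \]
holds up to a real number, some power of which is rational and prime to $p$.
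\end{corollary}

\begin{proof}
Let $L$ be the Galois closure of the splitting field. The prime $p$ is admissible for all subfields of $L$. So $\delta(\Ind_F^\Q X(T))=0$, by Theorem \ref{main2},
Lemma \ref{artin} and Artin induction. Put $D=X(T)\otimes\Q_p/\Z_p(2)$. By \cite[\S4.2]{yama}, the $p$-part of $K^T(O_F)$ is the kernel of
\[ H^2(O_{F,S},X(T)\otimes\Z_p(2))=H^1(O_{F,S},D)/\mathrm{div}\to\bigoplus_{v\in S,\ v\nmid p}H^1(F_v^{nr},D)^{\mathrm{Frob}_v}. \]
This map is surjective by Poitou-Tate duality, since no condition is imposed above $p$. The group $H^1(F_v^{nr},D)=D_{I_v}(-1)$ is divisible. So the order of the summand at
$v$ is the $p$-part of $\det(1-\nrm v\,\mathrm{Frob}_v\mid X(T)_{I_v}\otimes\Q)$. These determinants are the factors by which $L_S^*$ differs from $L^*$, apart from those
above $p$, which are $p$-adic units.
\end{proof}

\end{document}
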